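# Polynomial bounds for the irreducibility of polynomials with a large gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schinzel proved that, apart from obvious exceptions, the non-reciprocal part of $x^Nc(1/x)+d(x)$ is irreducible for $N>N_0(c,d)$. The known general bounds for $N_0$ are at least exponential in $w$, the sum of the squares of the coefficients. We prove $N_0\le 10^{10}mw^4$, where $m$ bounds the degrees of $c$ and $d$, without the robustness hypothesis of Sawin, Shusterman and Stoll. For robust pairs of bounded degree we prove $N_0\ll w^{3/2}(\log w)^7$. The first result extends to polynomials $F(x,x^n)$.

## 1. Introduction

For $p\in\mathbb Z[x]$ put $\tilde p(x)=x^{\deg p}p(1/x)$, and let $\|p\|$ be the sum of the squares of the coefficients. Call $p$ *reciprocal* if $\tilde p=\pm p$. The *non-reciprocal part* of $p$ is $p$ with its reciprocal irreducible factors removed. Irreducibility is always over $\mathbb Q$.

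Let $c,d\in\mathbb Z[x]$ satisfy
$$c(0)d(0)\ne0,\qquad \gcd\nolimits_{\mathbb Z[x]}(\tilde c,d)=1,\qquad c\neq\pm d. \tag{1}$$
Put
$$f_N=x^Nc(1/x)+d(x),\qquad w=\|c\|+\|d\|,\qquad m=\max\{1,\deg c,\deg d\}.$$
The pair $(c,d)$ is *Capellian* if $-d(x)/c(1/x)$ is a $p$th power for some prime $p$, or $-4$ times a fourth power, in $\mathbb Q(x)$. Following [SSS], it is *robust* if every factorization $cd=ab$ in $\mathbb Z[x]$ has these two properties:

* **(R1)** $\|a\|+\|b\|\ge w-1$, and $a+b\ne0$ if equality holds.
* **(R2)** If $a(x)a(1/x)+b(x)b(1/x)=c(x)c(1/x)+d(x)d(1/x)$, then $(a,b)=\pm(c,d)$ or $\pm(d,c)$.

### Previous results

For non-Capellian pairs, Schinzel [Sc] proved that the non-reciprocal part of $f_N$ is irreducible for $N>N_0$, with $N_0$ doubly exponential in a power of $w$. Filaseta, Ford and Konyagin [FFK] obtained
$$N_0\le \deg c+2\max\{5^{4(w+t)-15},\ m(5^{2(w+t)-8}+\tfrac14)\},$$
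where $t$ is the number of terms of $f_N$. The main theorem of Sawin, Shusterman and Stoll [SSS] is
$$N_0\le(1+\deg c+\deg d)\,2^{w}\qquad\text{for robust pairs.}$$
They state a conjecture that would give a bound quadratic in $w$ for robust pairs of fixed degree. They also show that their method cannot do better than quadratic.

Filaseta [Fi] extended the method of [FFK] to $F(x,x^n)$, again with thresholds exponential in $w$. For coefficients in $\{0,1\}$, Filaseta and Matthews [FM] proved a bound linear in $m$. To my knowledge, no bound subexponential in $w$ was known for general coefficients, even for robust pairs.

### New results

**Theorem A.** *If $(c,d)$ satisfies (1) and is not Capellian, then the non-reciprocal part of $f_N$ is irreducible for all*
$$N\ge10^{10}\,m\,w^4.$$

**Theorem B.** *There is an effective constant $C(m)$ such that, if $(c,d)$ satisfies (1) and is robust, then the non-reciprocal part of $f_N$ is irreducible for all*
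$$N\ge C(m)\,w^{3/2}(\log w)^7.$$

Theorem A removes robustness and replaces the exponential by a polynomial, while remaining linear in the degree. It is numerically smaller than the bound of [SSS] once $w\ge57$. For fixed degree, Theorem B goes below the conjectural quadratic bound. The questions of [SSS] on whether $N_0$ is logarithmic in $w$ are not settled here.

By [SSS, §1], all reciprocal irreducible factors of $f_N$ are cyclotomic when $N$ exceeds an explicit $N_1\ll m(\log 6m)^3\log w$. If also $N>N_1$, both theorems therefore hold for the non-cyclotomic part.

Theorem A follows from a more general result.

**Theorem C.** *Let $F=\sum_{j=0}^rF_j(x)y^j\in\mathbb Z[x,y]$, with $r,m\ge1$, $F_0(0)\ne0$, $F_r\ne0$ and $\deg F_j\le m$. Put $w=\sum_j\|F_j\|$ and $Q=(36rw)^{r+1}$. Suppose that $n\ge5000\,mQ^2$ and that*
$$H_q(x,u)=F(x,x^nu^q)$$
*is irreducible in $\mathbb Q[x,u]$ for $1\le q<Q$. Then $F(x,x^n)$ has at most one non-reciprocal irreducible factor, counted with multiplicity.*

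*Proof of Theorem A from Theorem C.* Take $F=\tilde c(x)y+d(x)$ and $n=N-\deg c$. The size condition holds because $5000\cdot36^4<8.4\cdot10^9$.

Suppose that $-d/(x^n\tilde c)=\zeta\Psi^k$ with $\Psi\in\mathbb Q(x)$, where $(\zeta,k)$ is $(1,p)$ for a prime $p$, or $(-4,4)$. Since $x,\tilde c,d$ are pairwise coprime, $k$ divides $n$ and $\deg c$. Hence $k\mid N$ and $(c,d)$ is Capellian, contrary to assumption. By Capelli's theorem and Gauss's lemma, every $H_q$ is therefore irreducible.

So $f_N$ has at most one non-reciprocal irreducible factor. It has at least one, because $c\ne\pm d$ makes $f_N$ non-reciprocal. ∎

### Method

Suppose that $F(x,x^n)=gh$. We apply the arithmetic Hodge index theorem on each curve $H_q=0$ and average over $q$, using the argument of Roth's discrepancy theorem [Ro]. This forces $\operatorname{Res}(g,h)$ to be large. On the other hand, if $g$ is irreducible and non-reciprocal, then Ljunggren's auxiliary polynomial $\tilde gh$ [Lj] shows that this resultant is small.

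Combining the Hodge index theorem with Green functions of open sets is in the spirit of Bost [Bo]. The use of $|\operatorname{Res}(g,\tilde g)|\ge1$ is classical in work on Lehmer's problem. The proof of Theorem B, in §7, is independent of §§2–6.

Throughout, $M(\cdot)$ is Mahler measure and $\mu$ is normalized arc length on the unit circle. We put $\alpha^*=\alpha$ if $|\alpha|\le1$, and $\alpha^*=1/\bar\alpha$ otherwise.

## 2. Heights of the factors

In §§2–6 we assume the hypotheses of Theorem C. Dividing by the content, we may assume that $F$ is primitive. Put $f=F(x,x^n)$ and $N=\deg f$, so that $rn\le N\le rn+m$.

Since $n>m$, the polynomial $f$ is primitive and $\|f\|=w\ge2$. In particular $M(f)\le\sqrt w$, and $|f|\le w$ on the unit circle. Also $Q\ge72^2$. The polynomial $F$ is irreducible because $H_1$ is.

Let $\Pi$ be the harmonic function on the unit disc with boundary values $\sum_j|F_j|^2$. These values form a trigonometric polynomial of degree at most $m$ with constant term $w$. The absolute values of its coefficients sum to at most $w^2$, so $\Pi\le w^2$.

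**Lemma 1.** *Let $g$ be a primitive irreducible factor of $f$ of degree $D$, and put $\Lambda=\frac12\sum_{g(\alpha)=0}\log(1+\Pi(\alpha^*))$. Then:*

1. $(n-m)\log M(g)\le\min\{\Lambda,\ D\log w\}$.
2. $\Lambda\le\frac D2\log(2wN/D)$.
3. *If $g$ is non-reciprocal, then $N/D\le4r\log w$ and $g^2\nmid f$.*

*Proof.* (1) If $g(\alpha)=0$, then $\alpha^n$ is a root of the nonzero polynomial $F(\alpha,y)$. Let $a$ be the leading coefficient of that polynomial. At a finite place $\mathfrak p$ of $\mathbb Q(\alpha)$, Gauss's lemma gives
$$|a|_{\mathfrak p}\max(1,|\alpha|_{\mathfrak p})^n\le\max(1,|\alpha|_{\mathfrak p})^m.$$
At a complex embedding, Landau's inequality and subharmonicity (inside or outside the disc) give
$$|a|\max(1,|\alpha|)^n\le\Big(\sum_j|F_j(\alpha)|^2\Big)^{1/2}\le\max(1,|\alpha|)^m\,\Pi(\alpha^*)^{1/2}.$$
The product formula yields $(n-m)\log M(g)\le\frac12\sum_\alpha\log\Pi(\alpha^*)$, which implies (1).

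(2) For $k\ge1$, the Fourier expansion of $\log|f|$ gives
$$\sum_{f(\alpha)=0}(\alpha^*)^k=-2k\int z^k\log|f|\,d\mu.$$
Since $M(f)\ge1$, we have $\int|\log|f||\,d\mu\le2\log w$. Therefore
$$\sum_{f(\alpha)=0}\Pi(\alpha^*)\le Nw+4mw^2\log w\le N(w+1).$$
Now use concavity of the logarithm and $1+N(w+1)/D\le2wN/D$.

(3) Smyth's theorem [Sm] gives $M(g)\ge1.3247\ldots$, so $\log M(g)>0.28$. By (1), $N/D\le4r\log w$. In particular $D>2mr$.

A multiple root $\alpha$ of $f$ gives a common zero $(\alpha,\alpha^n)$ of $F$ and $x\,\partial_xF+ny\,\partial_yF$. The second polynomial is nonzero, has no constant term, and has bidegree at most that of $F$. It is therefore coprime to $F$. By Bézout's theorem on $\mathbb P^1\times\mathbb P^1$, $f$ has at most $2mr$ distinct multiple roots. Hence $g^2\nmid f$. ∎

Suppose from now on that Theorem C fails. By Lemma 1 we can write $f=gh$ in $\mathbb Z[x]$, where $g$ is irreducible, non-reciprocal and coprime to $h$, and where $D=\deg g=\theta N$ satisfies
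$$2\le1/\theta\le4r\log w. \tag{2}$$

## 3. An inequality from the Hodge index theorem

Fix $1\le q<Q$. Let $X_q$ be the smooth projective curve over $\mathbb Q$ birational to $H_q=0$. The Riemann surface $X_q(\mathbb C)$ may be disconnected, but Galois permutes its components transitively. Thus a divisor of degree zero defined over $\mathbb Q$ has degree zero on every component.

Let $S=u^{-1}(1)\subset X_q(\mathbb C)$ and $e_P=\operatorname{ord}_P(u-1)$. The polynomial $H_q(x,1)=f$ has degree $N=\deg_xH_q$. Intersecting with the line $u=1$ in $\mathbb P^1\times\mathbb P^1$ therefore shows that $x$ maps $\sum_{P\in S}e_PP$ to the divisor of zeros of $f$. Split $S=S_g\sqcup S_h$ accordingly.

The points of $S_g$ have $e_P=1$ and correspond bijectively to the roots of $g$. At $P\in S_h$ we have $\operatorname{ord}_Ph(x)\ge e_P$. Put
$$\varepsilon_P=1-\theta\quad(P\in S_g),\qquad\varepsilon_P=-\theta\quad(P\in S_h).$$
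Then
$$\sum_Se_P\varepsilon_P=0,\qquad\sum_Se_P\varepsilon_P^2=\theta(1-\theta)N. \tag{3}$$

Suppose that $\gamma$ is a function such that $\gamma+\varepsilon_P\log|u-1|$ extends harmonically across each $P\in S$. Write $\gamma[P]$ for the value of this extension at $P$, and put
$$\mathcal E(\gamma)=\sum_Se_P\varepsilon_P\,\gamma[P].$$

We write $\Gamma_\Omega$ for the Green function of an open set $\Omega$. It has singularity $-\log|z|$ in a local coordinate, and it vanishes on pairs of points in different components.

**Proposition 2.** *Let $\Omega\subset X_q(\mathbb C)$ be an open set containing $S$ whose components have Green functions. Put $\gamma_\Omega=\sum_Se_P\varepsilon_P\Gamma_\Omega(\cdot,P)$. Then*
$$\mathcal E(\gamma_\Omega)\le\log|\operatorname{Res}(g,h)|.$$

We use the theorem of Faltings [Fa] and Hriljac [Hr], applied over the field of constants, in the following form.

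> **Hodge index theorem.** Let $\mathcal X$ be a regular integral surface, projective and flat over $\mathbb Z$. Let $Z_1,Z_2$ be $\mathbb Q$-linearly equivalent $\mathbb Q$-divisors which have degree zero and disjoint supports on the generic fibre. Let $\gamma_1$ be harmonic on $\mathcal X(\mathbb C)$ apart from singularities $-\operatorname{ord}_P(Z_1)\log|z|$. Then
> $$(Z_1\cdot Z_2)+\gamma_1(Z_2)\le0.$$
> Here $(\,\cdot\,)$ is the sum over primes $p$ of the intersection numbers above $p$, weighted by $\log p$.

*Proof of Proposition 2.* The divisor $\sum e_P\varepsilon_PP$ is defined over $\mathbb Q$ and has degree zero, so it has degree zero on each component. Hence there is a harmonic function $\gamma$ on $X_q(\mathbb C)\setminus S$ with singularities $-\varepsilon_P\log|u-1|$.

*Step 1: $\mathcal E(\gamma_\Omega)\le\mathcal E(\gamma)$.* This is the Dirichlet principle, as used by Nehari [Ne]. By exhaustion we may assume that $\Omega$ has smooth boundary. Extend $\gamma_\Omega$ by zero. Then $\phi=\gamma-\gamma_\Omega$ is Lipschitz, and it is harmonic throughout $\Omega$. Green's formula gives
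$$\int\nabla\gamma\cdot\nabla\phi=2\pi\sum_Se_P\varepsilon_P\phi(P),\qquad\int\nabla\gamma_\Omega\cdot\nabla\phi=0.$$
Thus $\mathcal E(\gamma)-\mathcal E(\gamma_\Omega)=\frac1{2\pi}\int|\nabla\phi|^2\ge0$.

*Step 2: the finite places.* Start with the integral hypersurface $H_q=0$ in $\mathbb P^1_{\mathbb Z}\times\mathbb P^1_{\mathbb Z}$. Let $[g]$ and $[h]$ be the horizontal divisors on $\mathbb P^1_{\mathbb Z}$ defined by $g$ and $h$. Blow up the intersection of $\{u=1\}$ with $x^*[g]$, and resolve singularities [Li]. This gives a regular projective model $\mathcal X$ of $X_q$, with morphisms $x,u:\mathcal X\to\mathbb P^1_{\mathbb Z}$.

Let $U_0,U_1,U_\infty$ be the pullbacks by $u$ of the sections $0,1,\infty$. They are pairwise disjoint. By construction, the ideal $\mathcal O(-U_1)+\mathcal O(-x^*[g])$ equals $\mathcal O(-E)$ for an effective divisor $E$. Hence
$$E'=U_1-E\qquad\text{and}\qquad x^*[g]-E$$
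are effective and disjoint. On the generic fibre, $E$ and $E'$ are the parts of $\sum e_PP$ supported on $S_g$ and $S_h$ respectively.

A vertical component of $U_1$ above $p$ is mapped by $x$ into the zero set of the binary form $f$ modulo $p$. This set is finite, because $f$ is primitive. Hence $x_*E'=[h]$, and the projection formula gives
$$(E\cdot E')=(x^*[g]\cdot E')=([g]\cdot[h])=\log|\operatorname{Res}(g,h)|.$$
Put
$$Z_1=E-\theta U_\infty,\qquad Z_2=(1-\theta)U_0-E'.$$
These divisors have degree zero and are disjoint on the generic fibre. Their difference $U_1-\theta U_\infty-(1-\theta)U_0$ is $\mathbb Q$-principal. Since $E$ and $E'$ lie in $U_1$,
$$(Z_1\cdot Z_2)=-(E\cdot E')=-\log|\operatorname{Res}(g,h)|.$$

*Step 3: the infinite places.* We may take $\gamma_1=\gamma-\theta\log|u-1|$. Then
$$\gamma_1(Z_2)=(1-\theta)\gamma(U_0)-\sum_{S_h}e_P\gamma[P].$$
The sum of $\gamma$ over the fibre $u=t$, with multiplicities, is harmonic on $\mathbb P^1\setminus\{1\}$. By (3) it tends to $\sum_Se_P\gamma[P]$ as $t\to1$, so it is constant. Thus $\gamma(U_0)=\sum_Se_P\gamma[P]$, and $\gamma_1(Z_2)=\mathcal E(\gamma)$. The Hodge index theorem now gives $\mathcal E(\gamma)\le\log|\operatorname{Res}(g,h)|$. ∎

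## 4. A discrepancy lemma

Let $J$ be a finite interval of integers, and let $\varepsilon_a\in[-1,1]$ for $a\in J$. Write $\varepsilon(A)=\sum_{a\in A}\varepsilon_a$, and put
$$V_q(J)=\sum_A\frac{\varepsilon(A)^2}{|A|^2}.$$
Here $A$ runs over the nonempty arithmetic progressions of difference $q$ in $J$, including singletons. The weights
$$\lambda_q=\frac{2(Q-q)}{Q(Q-1)}\qquad(1\le q<Q)$$
sum to $1$.

**Lemma 3.** *With $\sigma=\sum_{a\in J}\varepsilon_a^2$, we have*
$$\sum_q\lambda_qV_q(J)\ge(\log Q-2)\sigma-25Q^2.$$

*Proof.* Let $(y_a)$ be a finitely supported real sequence, and put $\rho(j)=\sum_ay_ay_{a+j}$. Expanding $\sum_a(\sum_{i=0}^{Q-1}y_{a+ij})^2\ge0$ gives $\sum_q\lambda_q\rho(jq)\ge-\rho(0)/(Q-1)$. Hence, for $1\le\ell\le Q$,
$$\sum_q\lambda_q\sum_a\Big(\sum_{j=0}^{\ell-1}y_{a+jq}\Big)^2\ge\Big(\ell-\frac{\ell(\ell-1)}{Q-1}\Big)\rho(0)\ge\ell\Big(1-\frac\ell Q\Big)\rho(0). \tag{4}$$

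Let $Y_k=\sum_q\lambda_q\sum_A\varepsilon(A)^2$, where $A$ runs over the progressions of difference $q$ in $J$ with $|A|\le k$. For $1\le k<Q$ put $R=R_k=\lceil4Q\sqrt{kQ}\,\rceil\ge kQ$. We claim that
$$Y_k\ge\frac{k(k+1)}2\Big[\Big(1-\frac kQ-\frac{2kQ}R\Big)\sigma-3R\Big]. \tag{5}$$

This is trivial if $|J|\le3R$. Otherwise, for $0\le b<R$, let $J_b$ be $J$ with $b$ elements removed from each end. Apply (4) to $y=\varepsilon\mathbf 1_{J_b}$, sum over $\ell\le k$, and average over $b$. The left side consists of terms $\varepsilon(A\cap J_b)^2$, for progressions $A\subset\mathbb Z$ of length at most $k$.

Since $|J_b|>kQ$, such an $A$ protrudes from at most one end of $J_b$. Fix $q$ and a nonempty progression $A'\subset J$. For each end, $A'$ arises by truncation at that end for at most $q$ values of $b$, each time from at most $k$ progressions $A$. Its average multiplicity is therefore at most $1+2kQ/R$. Thus
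$$\Big(1+\frac{2kQ}R\Big)Y_k\ge\frac{k(k+1)}2\Big[\Big(1-\frac kQ\Big)\sigma-3R\Big],$$
which implies (5).

By partial summation, $\sum_q\lambda_qV_q(J)\ge\sum_{k<Q}Y_k\,(k^{-2}-(k+1)^{-2})$. Moreover
$$\frac{k(k+1)}2\Big(\frac1{k^2}-\frac1{(k+1)^2}\Big)=\frac12\Big(\frac1k+\frac1{k+1}\Big)$$
lies between $\log(1+1/k)$ and $1/k$. Therefore
$$\sum_q\lambda_qV_q(J)\ge\sigma\log Q-\sigma\sum_{k<Q}\Big(\frac1Q+\frac{2Q}{R_k}\Big)-\sum_{k<Q}\frac{3R_k}k.$$
Since $\sum_{k<Q}k^{-1/2}\le2\sqrt Q$, the last two sums are at most $2$ and $24Q^2+3Q$ respectively. ∎

## 5. A lower bound for the resultant

### Cutting the curve into strips

Write $X=X_1(\mathbb C)$, and denote the function $u$ on $X_1$ by $v$. Thus $X$ is the normalization of $F=0$, and $v=y/x^n$ has degree $N$. Put $X^\circ=v^{-1}(\mathbb C^\times)$. The coefficient of $x^N$ in $H_1(x,v)$ is a monomial in $v$, so $x$ has no pole on $X^\circ$.

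Over $X^\circ$, the surface $X_q(\mathbb C)$ is the unramified cover $u^q=v$. This identifies the data $S,e_P,\varepsilon_P$ for all $q$.

Let $m'=\deg_xF$. Adjunction on $\mathbb P^1\times\mathbb P^1$ bounds the Euler characteristic by $-\chi(X)\le2m'r-2m'-2r$. The set $X\setminus X^\circ$ consists of zeros and poles of $x$ and $y$, so it has at most $2r+2m'$ points. By Riemann–Hurwitz, the total ramification of $v$ on $X^\circ$ is
$$-\chi(X^\circ)\le2mr.$$

Choose $\tau\in(1/3,2/3)$ so that the ray $\mathcal R=e^{2\pi i\tau}\mathbb R_{>0}$ contains no critical value of $v$. Call the components of $v^{-1}(\mathbb C^\times\setminus\mathcal R)$ *cells*. A cell is *good* if $v$ has degree one on it, and *bad* otherwise. A cell of degree $k$ has ramification at least $k-1$. Hence the bad cells have total degree at most $4mr$.

In the coordinate $z$ given by $v=e^{2\pi i(z+\tau)}$, a good cell is a vertical strip of width one. A cell of degree $k$ has $k$ left edges and $k$ right edges. Each lift of $\mathcal R$ occurs once as a left edge and once as a right edge.

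Glue adjacent good cells into maximal chains. A chain that does not close up ends at a left edge of a bad cell, so there are at most $4mr$ such chains. A chain that closes up is a whole component of $X^\circ$. There are at most $r$ of these, and we cut each along one edge.

We obtain at most $5mr$ disjoint open strips
$$W\cong\{0<\operatorname{Re}z<L\},\qquad L=L_W\in\mathbb N.$$
They contain all the good cells and avoid the bad ones. The points of $S$ in $W$ are $z_a=a-\tau$ for $1\le a\le L$, and they have $e_P=1$. Denote their values $\varepsilon_P$ by $\varepsilon_a$. Put $J_W=\{Q+1,\dots,L-Q\}$, which may be empty.

To treat the bad cells, put
$$\eta=Q^{-2w}/(3rw),$$
and let $B$ be the part of the bad cells where $|v-1|<\eta$. Define
$$\gamma_g=\sum_{S_g\cap B}\Gamma_B(\cdot,P),\qquad\gamma_h=\sum_{S_h\cap B}e_P\Gamma_B(\cdot,P),\qquad\kappa=\sum_{S_g\cap B}\gamma_h(P).$$
The quantity $\kappa$ accounts for roots of $g$ that are very close to roots of $h$. It will appear in both bounds for the resultant, so we never need to estimate it separately.

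**Proposition 4.** *We have*
$$\log|\operatorname{Res}(g,h)|+\kappa\ge\theta(1-\theta)N(\log Q-2)-126\,mrQ^2.$$

*Proof.* Fix $q<Q$. Each strip $W$ has $q$ disjoint lifts $W_b$ to $X_q(\mathbb C)$, indexed by $b$ modulo $q$, on which $u=e^{2\pi i(z+\tau-b)/q}$. The points of $W_b$ with $u=1$ are the $z_a$ with $a\equiv b\pmod q$. Lift $B$ by the principal branch $u=v^{1/q}$.

Let $\Omega$ be the disjoint union of all these lifts. It contains $S$. We estimate the contribution of each piece to $\mathcal E(\gamma_\Omega)$.

*The set $B$.* Here $\gamma_g+\gamma_h=\log(\eta/|v-1|)$ and $\gamma_\Omega=(1-\theta)\gamma_g-\theta\gamma_h$. Since $|v-1|\sim q|u-1|$ near $S$,
$$\gamma_\Omega[P]=\begin{cases}(1-\theta)\log(\eta/q)-\gamma_h(P),&P\in S_g\cap B,\\ -\theta\log(\eta/q)+\gamma_g(P),&P\in S_h\cap B.\end{cases}$$
By the symmetry of $\Gamma_B$, the contribution is
$$\log(\eta/q)\sum_{S\cap B}e_P\varepsilon_P^2-\kappa\ \ge\ -4mr\log(Q/\eta)-\kappa. \tag{6}$$

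*A strip $W_b$.* Put $\omega=\pi/(2L)$. At real points the Green function of the strip is
$$\Gamma(s,t)=\log\Big|\frac{\sin\omega(s+t)}{\sin\omega(s-t)}\Big|.$$
On $0<s<t<L$ define a measure $\nu$ by the density
$$-\partial_s\partial_t\Gamma=\frac{\omega^2}{\sin^2\omega(s+t)}+\frac{\omega^2}{\sin^2\omega(t-s)}\ge\frac1{(t-s)^2}.$$
Since $\Gamma$ vanishes for $s=0$ and for $t=L$,
$$\Gamma(s_0,t_0)=\nu\{s<s_0,\ t>t_0\}\qquad(s_0<t_0). \tag{7}$$

In what follows, all indices are congruent to $b$ modulo $q$. The contribution of $W_b$ is
$$\sum_{a\ne a'}\varepsilon_a\varepsilon_{a'}\Gamma(z_a,z_{a'})+\sum_a\varepsilon_a^2\log\frac{2\pi\sin(2\omega z_a)}{q\omega}.$$
For small $\xi>0$, let $I_\xi(s,t)$ be the sum of the $\varepsilon_a$ with $[z_a-\xi,z_a+\xi]\subset(s,t)$. Expanding $I_\xi^2$ and using (7), we see that the contribution equals
$$\int I_\xi^2\,d\nu+\log\frac{4\pi\xi}q\sum_a\varepsilon_a^2+o(1)\qquad(\xi\to0). \tag{8}$$

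Let $A\subset J_W$ be a progression of difference $q$ and length $\ell$, running from $a$ to $a'$. On the rectangle
$$z_a-q<s<z_a-\xi,\qquad z_{a'}+\xi<t<z_{a'}+q,$$
we have $I_\xi=\varepsilon(A)$. The $\nu$-measure of this rectangle is at least
$$\log\frac{(\ell q+\xi)^2}{((\ell-1)q+2\xi)(\ell+1)q}.$$
For $\ell\ge2$ this tends to $\log\frac{\ell^2}{\ell^2-1}\ge\ell^{-2}$. For $\ell=1$, after adding $\log(4\pi\xi/q)$, it tends to $\log\pi>1$.

For a single index $a\notin J_W$, use the same rectangle with $1/4$ in place of $q$. The resulting coefficient of $\varepsilon_a^2$ in (8) is at least $\log(\pi/(4q))\ge-\log2Q$ in the limit.

All these rectangles are disjoint. Summing over $b$, the lifts of $W$ contribute at least
$$V_q(J_W)-2Q\log2Q. \tag{9}$$

*Averaging.* By (3),
$$\sum_W\sum_{a\in J_W}\varepsilon_a^2\ge\theta(1-\theta)N-4mr-10mrQ.$$
Combine Proposition 2 with (6) and (9), average with the weights $\lambda_q$, and apply Lemma 3 to each $J_W$. This gives the stated main term, with a loss of at most
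$$mr\big(125Q^2+11Q\log Q+10Q\log2Q+4\log(Q/\eta)\big).$$
Since $\log(Q/\eta)\le(2w+2)\log Q\le Q\log Q$ and $Q\ge72^2$, the loss is at most $126\,mrQ^2$. ∎

## 6. An upper bound, and the proof of Theorem C

We use Nazarov's form of Turán's lemma [Na]. If $p$ is a polynomial with $t$ terms and $T$ is a subset of the unit circle with $\mu(T)>0$, then
$$\max_{|z|=1}|p|\le\big(14/\mu(T)\big)^{t-1}\sup_T|p|.$$
Our $f$ has at most $w$ terms, and its maximum on the circle is at least $1$. Hence
$$\mu\{|f|\le s\}\le14s^{1/w}\qquad(0<s\le1). \tag{10}$$

**Proposition 5.** *With $\Lambda$ as in Lemma 1,*
$$\log|\operatorname{Res}(g,h)|+\kappa\le(r+1)\Lambda+\frac D2\log(r+1)+5mr\log w+\frac{14rwN}{Q^2}.$$

*Proof.* Put $G=\tilde gh$ and $\psi(x)=\log|G(x)|-N\log^+|x|$. Since $g$ is irreducible and non-reciprocal, $\operatorname{Res}(g,\tilde g)$ is a nonzero integer. Hence
$$\log|\operatorname{Res}(g,h)|\le\log|\operatorname{Res}(g,G)|=N\log M(g)+\sum_{P\in S_g}\psi(x(P)). \tag{11}$$
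We have $N\le r(n-m)+(r+1)m$ and $M(g)\le\sqrt w$. So Lemma 1 gives
$$N\log M(g)\le r\Lambda+mr\log w. \tag{12}$$

On the unit circle $|G|^2=|f|^2\le(r+1)\sum_j|F_j|^2$. By subharmonicity, for all $x\in\mathbb C$,
$$\psi(x)\le\log w,\qquad\psi(x)\le\tfrac12\log\big((r+1)\Pi(x^*)\big).$$
The second inequality gives
$$\sum_{S_g\setminus B}\psi(x(P))\le\Lambda+\frac D2\log(r+1). \tag{13}$$

It remains to treat the points in $B$. Let $\mu_X$ be the pullback of $\mu$ by $x:X\to\mathbb P^1$. It is the Riesz measure of $\log^+|x|$. Since $\operatorname{ord}_PG(x)\ge e_P$ for $P\in S_h$, the function
$$\psi\circ x+\gamma_h-N\int_B\Gamma_B(\cdot,P')\,d\mu_X(P')$$
is subharmonic on $B$. Its upper limits on $\partial B$ are at most $\log w$, so it is at most $\log w$ throughout $B$. Sum over $S_g\cap B$ and use $\gamma_g\le\log(\eta/|v-1|)$ to get
$$\sum_{S_g\cap B}\psi(x(P))+\kappa\le4mr\log w+N\int_B\log\frac\eta{|v-1|}\,d\mu_X. \tag{14}$$

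At a point of $B$ with $|x|=1$,
$$|f(x)|=|F(x,x^n)-F(x,x^nv)|\le3rw|v-1|.$$
Since $x$ has degree $r$, (10) shows that the integral in (14) is at most
$$r\int\log^+\frac{Q^{-2w}}{|f|}\,d\mu\le r\int_0^{Q^{-2w}}14s^{1/w}\,\frac{ds}s=\frac{14rw}{Q^2}.$$
Combining (11)–(14) proves the proposition. ∎

*Proof of Theorem C.* Compare Propositions 4 and 5. Since $N\ge5000\,mrQ^2$,
$$126\,mrQ^2+5mr\log w+14rwN/Q^2<N/32.$$
Put $s=N/D=1/\theta$. Apply Lemma 1(2) and divide by $(r+1)D$. Using $\frac{\log(r+1)}{2(r+1)}\le\frac1{2e}<0.184$, we get
$$\Big(1-\frac1s\Big)\big(\log(36rw)-1\big)\le\frac12\log(2ws)+0.184+\frac s{32(r+1)}.$$
By (2), $2\le s\le4r\log w$.

If $s\le4$, the left side exceeds $\frac12\log w+1.29$, while the right side is less than $\frac12\log w+1.287$.

If $s>4$, the left side exceeds $\frac34\log(rw)+1.9$. Using $\frac12\log\log w\le\frac18\log w+0.2$, the right side is at most
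$$\tfrac12\log(8rw\log w)+0.184+\tfrac18\log w<\tfrac34\log(rw)+1.5.$$

Both cases are impossible. This proves Theorem C, and with it Theorem A. ∎

## 7. Robust pairs: proof of Theorem B

Now let $f=f_N$, with $(c,d)$ satisfying (1), and put $\mathcal L=\log N$. Implied constants are effective and depend only on $m$. We assume that $N\ge w$ and that $N$ is large in terms of $m$.

We first show that Ljunggren's polynomial also has a gap. The main tool is equidistribution of conjugates via the discriminant, as in [Bi] and [FR].

**Lemma 6.** *Let $f=gh$ in $\mathbb Z[x]$ with $g$ irreducible, and write $G=\tilde gh=\sum_jG_jx^j$. For $1\le k\le\sqrt N/\mathcal L$,*
$$|G_k|\ll\frac{\sqrt w\,\mathcal L^2}k+\sqrt{\frac{wk}N}\,\mathcal L^{5/2}.$$

*Proof.* Put $H=\sqrt w\,\mathcal L$ and $T(z)=\sum_{j<k}G_jz^{k-j}$. Newton's identities give
$$kG_k=-\sum_{G(\beta)=0}T(1/\beta).$$
On the unit circle $|G|=|f|\ll\sqrt w$. The $L^1$ bound for the Dirichlet kernel shows that $T$ and $\sum_{j\ge k}G_jz^{j-k}$ are $O(H)$ on the closed disc. At a root $\beta$ of $G$ we have $T(1/\beta)=-\sum_{j\ge k}G_j\beta^{j-k}$. So each term of the Newton sum is $O(H)$.

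*Step 1: locating the roots.* Choose $\rho$ at distance at least $1/N$ from the moduli of all roots of $cd$, with
$$(m+3)\mathcal L\le N(1-\rho)\le(m+3)\mathcal L+4m+1.$$
On $|x|=\rho$ we have $|d|\ge N^{-m}$ and $|d'/d|\le mN$. On the same circle $f-d\ll N^{-m-2}$ and $(f-d)'\ll N^{-m-1}$. Hence $f'/f-d'/d\ll1$ there.

By Rouché's theorem, $f$ has at most $m$ roots in $|x|\le\rho$. The same holds for $\tilde f$. So all but at most $2m$ roots of $f$ satisfy $\rho<|\alpha|<1/\rho$. Call these roots *regular*.

Since $\rho^{-k}\ll1$, Bernstein's inequality gives $T^{(i)}\ll k^iH$ on $|z|\le1/\rho$ for $i\le2$. Apply the residue theorem to $T(1/x)(f'/f-d'/d)$ on $|x|>\rho$, noting that $T(0)=0$. It shows that the sum of $T(1/\alpha)$ over the regular roots of $f$ is $O(H)$.

The roots of $G$ are the roots of $h$ together with the numbers $1/\bar\alpha$ for $g(\alpha)=0$. Consequently
$$kG_k=\sum_{\substack{g(\alpha)=0\\ \alpha\text{ regular}}}\big(T(1/\alpha)-T(\bar\alpha)\big)+O(H).$$
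Write a regular root as $\alpha=e^{s+it}$, so that $s\ll\mathcal L/N$. With $T_1(t)=e^{-it}T'(e^{-it})$,
$$T(1/\alpha)-T(\bar\alpha)=-2sT_1(t)+O(s^2k^2H).$$
These errors sum to $O(H)$.

*Step 2: replacing $s$ by a function of $t$.* Put $n=N-\deg c$. Then $ns=\log|d(\alpha)/\tilde c(\alpha)|$. Write $d/\tilde c=a_0\prod_\lambda(x-\lambda)^{\pm1}$, and define
$$\ell(t)=\log|a_0|+\sum_\lambda\pm\log\max\{|e^{it}-\lambda|,\ 1/k\}.$$
Each summand is $O(\mathcal L)$ and is monotone on two complementary arcs. Thus
$$\ell\ll\mathcal L,\qquad\ell'\ll k,\qquad\int_0^{2\pi}|\ell'|\ll\mathcal L.$$

Outside $O(1)$ arcs of length $O(1/k)$, regular roots satisfy $ns-\ell(t)\ll k\mathcal L/N$. Within these arcs they satisfy $ns-\ell(t)\ll\mathcal L$. By the Erdős–Turán theorem [ET], the number of roots of $f$ with argument in an arc of length $\vartheta$ is $N\vartheta/2\pi+O(\sqrt{N\mathcal L})$. So the exceptional arcs account for $O(N/k)$ roots.

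It follows that $\sum|ns-\ell(t)|\ll N\mathcal L/k$, the sum being over the regular roots. With $\varphi=\ell T_1$, we obtain
$$kG_k=-\frac2n\sum_{g(\alpha)=0}\varphi(\arg\alpha)+O(H\mathcal L). \tag{15}$$

We have $\varphi\ll kH\mathcal L$ and $\varphi'\ll k^2H\mathcal L$. Since $T_1=i\frac d{dt}T(e^{-it})$, integration by parts bounds the mean of $\varphi$. Together with Parseval and Cauchy–Schwarz, this gives
$$\hat\varphi(0)\ll H\mathcal L,\qquad\sum_j|j|\,|\hat\varphi(j)|^2\ll k^3H^2\mathcal L^2. \tag{16}$$

*Step 3: equidistribution.* Let $D=\deg g$ and $\varrho=1-1/N$. For each root $\alpha$ of $g$ put $z_\alpha=\varrho\alpha^*$. For distinct roots $\alpha,\beta$,
$$|1-z_\alpha\bar z_\beta|\ge\varrho\,|1-\alpha^*\overline{\beta^*}|\ge\frac{\varrho\,|\alpha-\beta|}{\max(1,|\alpha|)\max(1,|\beta|)}.$$
Also $1-|z_\alpha|^2\ge1/N$. Since the discriminant of $g$ is a nonzero integer,
$$\sum_{j\ge1}\frac1j\Big|\sum_\alpha z_\alpha^j\Big|^2=-\sum_{\alpha,\beta}\log|1-z_\alpha\bar z_\beta|\le D\mathcal L+2D\log M(g)+O(D)\ll N\mathcal L. \tag{17}$$

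Let $\Phi$ be the harmonic extension of $\varphi$ to the disc. The Poisson formula gives
$$\Phi(z_\alpha)-\varphi(\arg\alpha)\ll(1-|z_\alpha|)\,\mathcal L\sup|\varphi'|.$$
Moreover $\sum_\alpha(1-|z_\alpha|)\le1+2\log M(g)\ll\mathcal L$. Expand $\Phi$ in its Fourier series and apply Cauchy–Schwarz with (16) and (17). This gives
$$\sum_\alpha\varphi(\arg\alpha)\ll NH\mathcal L+k^2H\mathcal L^3+k^{3/2}H\mathcal L\sqrt{N\mathcal L}.$$
The middle term is at most the first. Substituting in (15) proves the lemma. ∎

*Proof of Theorem B.* Suppose that $f$ has at least two non-reciprocal irreducible factors, counted with multiplicity.

We first find such a factor $g$ for which $h=f/g$ is also non-reciprocal. Start with any non-reciprocal irreducible factor $g_1$. If $f/g_1$ is non-reciprocal, take $g=g_1$. Otherwise $f/g_1$ has a pair of non-associate irreducible factors $g_2,\tilde g_2$. One of them is not associate to $g_1$; call it $g$. Then $f/\tilde f=\pm g_1/\tilde g_1\ne\pm g/\tilde g$, so $f/g$ is non-reciprocal.

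Thus $G=\tilde gh$ satisfies
$$G\tilde G=f\tilde f,\qquad\|G\|=w,\qquad G\ne\pm f,\ \pm\tilde f.$$

Take $K=\lceil C_1\sqrt w\,\mathcal L^2\rceil$, with $C_1$ large in terms of $m$. Then take $C_2$ large in terms of $C_1$ and $m$. If $C(m)$ is large enough, the hypothesis of Theorem B implies $N\ge C_2w^{3/2}\mathcal L^7$. In particular $2K\le\sqrt N/\mathcal L$.

Apply Lemma 6 to $f=gh$ and to $\tilde f=\tilde g\tilde h$. For $K\le k\le2K$, the $k$th coefficients of $G$ and of $\tilde G$ have absolute value less than $1$, so they vanish. Therefore
$$G=a(x)+E(x)+x^Nb(1/x),$$
where $\deg a,\deg b<K$ and all exponents in $E$ lie strictly between $2K$ and $N-2K$.

We finish as in [SSS]. We have $f\tilde f\equiv cd\pmod{x^{N-m}}$. Reducing $G\tilde G=f\tilde f$ modulo $x^{2K+1}$ gives $ab=cd$. In particular $\deg a,\deg b\le2m$. By (R1),
$$\|E\|=w-\|a\|-\|b\|\le1.$$

If $E=0$, then $G\tilde G=f\tilde f$ gives the identity in (R2). Hence $G=\pm f$ or $G=\pm\tilde f$, a contradiction.

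If $E=\pm x^j$, the same equation gives
$$x^jb+x^{N-j}a\equiv0\pmod{x^{N-2m}}.$$
Since $a(0)b(0)\ne0$, this forces $j=N/2$ and then $a+b=0$. As $\|a\|+\|b\|=w-1$, this contradicts (R1).

So the non-reciprocal polynomial $f$ has exactly one non-reciprocal irreducible factor. ∎
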